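\documentclass[12pt]{amsart}

\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\oB}{\overline B}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Submetries of Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every submetry between finite-dimensional Teichm\"uller spaces of complex dimension at least two is composed of forgetful maps, extended mapping classes and the two hyperelliptic isomorphisms. No smoothness is assumed, and the map may be defined only on a domain. The holomorphic case is a conjecture of Gekhtman and Greenfield. The target need not be given in advance: a submetry from a Teichm\"uller space to any Finsler manifold of real dimension at least five is a forgetful map followed by a local isometry.
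\end{abstract}

\maketitle

\section{Introduction}

Let $\cT_{g,n}$ be the Teichm\"uller space of surfaces of genus $g$ with $n$ labelled punctures. Its Teichm\"uller distance, which is also its Kobayashi distance, is denoted by $d_\cT$. By a \emph{Finsler manifold} we mean a connected smooth manifold $N$ with a locally H\"older continuous field of norms on its tangent spaces. The norms need not be smooth or strictly convex. The induced distance is $d_N$.

Let $U\subset\cT_{g,n}$ be open. A $C^1$ map $F:U\to N$ is an \emph{isometric submersion} if each $dF_X$ maps the closed unit ball onto the closed unit ball. An arbitrary map $F:U\to N$ is a \emph{local submetry} if
\[
 F(\oB(X,r))=\oB(F(X),r),\qquad X\in U,\quad 0<r<r_0,
\]
where $r_0>0$ can be chosen locally uniformly in $X$.

The basic examples are the forgetful maps, which fill in some of the punctures, and the hyperelliptic isomorphisms $\cT_{1,2}\to\cT_{0,5}$ and $\cT_{2,0}\to\cT_{0,6}$. A \emph{standard map} is a forgetful map (possibly the identity), which may be followed by one of these isomorphisms and then by a forgetful map $\cT_{0,6}\to\cT_{0,5}$. We require its target to have complex dimension at least two. With the two isomorphisms fixed, there are finitely many standard maps on $\cT_{g,n}$.

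The isometries of Teichm\"uller spaces were found by Royden \cite{Royden} and Earle--Kra \cite{EarleKra}. For isometric embeddings see \cite{AntDisks,BenirschkeServan}. Much less is known about submersions. Antonakoudis \cite{AntThesis} excluded holomorphic isometric submersions onto bounded symmetric domains of dimension at least two. Gekhtman and Greenfield \cite[Theorem~1.1]{GG} proved that a holomorphic isometric submersion $\cT_{g,n}\to\cT_{\gamma,m}$ is forgetful, up to a mapping class, when $\gamma\ge1$ and $2\gamma+m\ge5$. In these two results the map is holomorphic and the target is prescribed. Our first result needs neither assumption.

\begin{theorem}\label{thm:finsler}
Let $U\subset\cT_{g,n}$ be a domain, let $N$ be a Finsler manifold and let $F:U\to N$. Suppose that $\dim_\RR N\ge5$, or that $N$ is a complex surface with complex norms and $F$ is holomorphic. The following conditions are equivalent:
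\begin{enumerate}
\item[(a)] $F$ is an isometric submersion;
\item[(b)] $F$ is a local submetry;
\item[(c)] there is a standard map $\pi:\cT_{g,n}\to\cT'$ such that, near every point of $U$, we have $F=G\circ\pi$, where $G$ maps an open subset of $\cT'$ isometrically onto an open subset of $N$.
\end{enumerate}
\end{theorem}

For example, if $g\ge3$, then $\cT_{g,0}$ has no submetry onto a Finsler manifold of real dimension $k$ with $5\le k<6g-6$. Some lower bound on the dimension is necessary, since the diagonal entries of the period matrix are holomorphic isometric submersions onto the upper half-plane. This is due to McMullen; see \cite[Remark~2]{GG}. Thus the holomorphic statement is sharp. We do not settle the case of general targets of real dimension three or four.

For Teichm\"uller targets no such gap remains.

\begin{theorem}\label{thm:teich}
Let $U\subset\cT_{g,n}$ be a domain, let $3\gamma-3+m\ge2$ and let $F:U\to\cT_{\gamma,m}$. The following conditions are equivalent:
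\begin{enumerate}
\item[(a)] $F$ is an isometric submersion;
\item[(b)] $F$ is a local submetry;
\item[(c)] $F$ is the restriction of a composition of forgetful maps, elements of extended mapping class groups, and the hyperelliptic isomorphisms or their inverses.
\end{enumerate}
In particular, every such map is holomorphic or anti-holomorphic.
\end{theorem}

For holomorphic $F$ and $U=\cT_{g,n}$ this is \cite[Conjecture~1.2]{GG}, whose genus zero case has, to our knowledge, remained open.

The form of our theorems and the use of Rademacher's theorem follow Edigarian's work on the symmetrized bidisc \cite{Edigarian}. There a distance-preserving map is differentiated almost everywhere, and the singularities of the norm, restricted to a \emph{real} subspace, are shown to determine the orbit of the base point. We prove that the Teichm\"uller conorm on any real subspace of dimension at least five determines, up to finitely many choices, a surface from which that subspace is pulled back. The singularities we use are those of the measure generating the norm. This is a real form of the equimeasurability method of Rudin \cite{Rudin} and Markovic \cite{Markovic}, which is also used in \cite{EarleMarkovic,AntThesis,GG}.

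\section{Basic formulas}

We write $\cT=\cT_{g,n}$. For a surface $X$ of finite type, $\widehat X$ is its compactification and $Q(X)$ is the space of integrable holomorphic quadratic differentials, with the norm $\|\varphi\|=\int_X|\varphi|$. Its elements have at most simple poles at the punctures.

We recall some standard facts; see \cite{GardinerLakic,EarleEells}. The distance $d_\cT$ is complete and comes from a locally Lipschitz Finsler metric, whose dual at $X$ is the normed space $Q(X)$. Both the norm and the conorm are strictly convex and differentiable away from $0$. Hence the relation $\varphi(u)=1$ is a homeomorphism between unit vectors $u$ and unit real covectors $\varphi$. Distinct points $X,Y$ are joined by a unique geodesic. Let $u(X,Y)$ be its initial unit vector and $\varphi(X,Y)$ the corresponding covector. Then $\varphi(X,Y)$ is continuous in $(X,Y)$ by \cite{Earle}, and in a chart centered at $X$,
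\begin{equation}\label{eq:exp}
 Y=d_\cT(X,Y)\,u(X,Y)+o(d_\cT(X,Y)),\qquad Y\to X.
\end{equation}

A standard map $\pi$ is a holomorphic isometric submersion. Let $W^\pi_X\subset Q(X)$ be the image of $d\pi_X^*$. If a set $I$ of punctures is retained, then $W^\pi_X=Q(\widehat X\setminus I)$, and $I$ is the set of poles of this space. The only other possibility occurs in genus two, where $W^\pi_X$ may consist of the elements of $Q(\widehat X)$ vanishing at one Weierstrass point. Therefore two of the bundles $W^\pi$ which agree at one point agree everywhere.

The first two lemmas concern regularity. For Riemannian manifolds compare \cite{BerestovskiiGuijarro}. The linearity argument below goes back to Figiel \cite{Figiel}.

\begin{lemma}\label{lem:blowup}
\textup{(i)} An isometric submersion $F:U\to N$ is a local submetry.

\textup{(ii)} Let $F:U\to N$ be a local submetry, let $X_j\to X\in U$ and $r_j\downarrow0$. In local charts, a subsequence of the maps
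\[
 x\longmapsto\frac{F(X_j+r_jx)-F(X_j)}{r_j}
\]
converges locally uniformly to a linear map $A:T_X\cT\to T_{F(X)}N$, and $A^*$ is an isometric embedding.
\end{lemma}

\begin{proof}
(i) The map $F$ does not increase lengths. By strict convexity, each $w\in T_{F(X)}N$ has a unique preimage of the same norm, and this preimage is continuous in $(X,w)$. Given a $C^1$ curve $c$ starting at $F(X)$, apply Peano's theorem on the $C^1$ manifold $\{(t,Y):F(Y)=c(t)\}$. We obtain a lift of $c$ from $X$ of the same length, provided that this length is less than $r$ and $\oB(X,r)\subset U$. Since $\oB(X,r)$ is compact, (i) follows.

(ii) The map $F$ is locally $1$-Lipschitz, and the rescaled distances converge to the norm distances. By the Arzel\`a--Ascoli theorem there is a limit $A$, with $A(0)=0$ and $A(\oB(x,r))=\oB(A(x),r)$ for all $x,r$. Let $\eta$ be a unit covector at $F(X)$ and let $w$ be a unit vector with $\eta(w)=1$. For $t>0$ choose $u_t^\pm$ with $\|u^\pm_t\|\le t$ and $A(u^\pm_t)=\pm tw$. Then $\|u_t^+-u_s^-\|\ge t+s$. Strict convexity gives one unit vector $u$ with $u^\pm_t=\pm tu$ for all $t$. Hence
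\[
 t-\|tu-x\|\le\eta(A(x))\le\|tu+x\|-t.
\]
As $t\to\infty$, both bounds tend to the derivative of the norm at $u$, evaluated on $x$. So $\eta\circ A$ is a linear functional of norm one for every unit $\eta$.
\end{proof}

\begin{lemma}\label{lem:bundle}
Let $F:U\to N$ be a local submetry. There is a continuous family of real subspaces $V_X\subset Q(X)$, $X\in U$, such that $V_X$ is linearly isometric to $T^*_{F(X)}N$ for every $X$, and $V_X$ is the image of $dF_X^*$ wherever $F$ is differentiable.
\end{lemma}

\begin{proof}
Work in a small ball, with charts centered at $X$ and $F(X)$. Take a limit $A$ as in Lemma~\ref{lem:blowup}, with $X_j=X$, and let $V$ be the image of $A^*$. Call a nearby point $Y$ \emph{horizontal} for $X$ if $d_N(F(X),F(Y))=d_\cT(X,Y)>0$. Every point near $F(X)$ and different from it is the image of a horizontal point.

If $Y$ is horizontal, then $F$ is isometric on the segment from $X$ to $Y$, so $\|Au(X,Y)\|=1$. Some unit covector in $V$ therefore takes the value $1$ on $u(X,Y)$. Thus $\varphi(X,Y)\in V$.

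Conversely, let $\varphi\in V$ be a unit covector, let $u$ be the unit vector with $\varphi(u)=1$, and put $w=Au$. Then $\|w\|=1$. Let $Y_j$ be \emph{any} horizontal points with $F(Y_j)=r_jw$. Each limit point $u'$ of $Y_j/r_j$ is a unit vector with $Au'=w$. Hence $\varphi(u')=1$ and $u'=u$. By \eqref{eq:exp},
\begin{equation}\label{eq:horizontal}
 \varphi(X,Y_j)\longrightarrow\varphi.
\end{equation}
So $V$ is the span of the covectors $\varphi(X,Y)$ with $Y$ horizontal. In particular it does not depend on $A$, and we call it $V_X$.

Suppose that $X_i\to X$ and $V_{X_i}\to V'$. For fixed large $j$, choose points over $r_jw$ which are horizontal for $X_i$. A subsequence converges to a point $Y_j$ which is horizontal for $X$, and $\varphi(X,Y_j)\in V'$. By \eqref{eq:horizontal} we get $V_X\subset V'$. The dimensions agree, so $V_X=V'$.
\end{proof}

The next lemma extends the parameter count of \cite{GG} to genus zero. The point is to count the punctures together with the branch values.

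\begin{lemma}\label{lem:generic}
There is a Borel set $\cG\subset\cT$ of full measure with the following property. Let $X\in\cG$, let $p:\widehat X\to Z$ be a nonconstant holomorphic map to a compact Riemann surface, and let $S\subset Z$ be finite with $\dim_\CC Q(Z\setminus S)\ge2$. Assume that every unramified point of $p$ over $S$ is a puncture of $X$. Then, for some standard map $\pi$, the surface $\pi(X)$ is conformally equivalent to $Z\setminus S$ and $W^\pi_X=p^*Q(Z\setminus S)$.
\end{lemma}

\begin{proof}
Let $\delta=\deg p$. If $\delta=1$, a forgetful map works. Assume $\delta\ge2$. Let $\gamma$ be the genus of $Z$, put $m=|S|$, and let $I$ be the set of unramified points over $S$, with $l=|I|$. A simple pole disappears at a ramification point, so $p^*Q(Z\setminus S)\subset Q(\widehat X\setminus I)$. Hence $3g-3+l\ge2$. It follows that $2g+l\ge4$, with equality only for $(g,l)=(2,0)$ or $(1,2)$.

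The total ramification over $S$ is at least $(m\delta-l)/2$. By the Riemann--Hurwitz formula, the number $b$ of branch values outside $S$ satisfies
\[
 b\le2g-2-\delta(2\gamma-2)-\tfrac12(m\delta-l).
\]
There are countably many topological types of marked coverings. For each type, the surfaces $\widehat X\setminus I$ which occur lie in a holomorphic image of $\cT_{\gamma,m+b}$ in $\cT_{g,l}$. This image is a null set if $3\gamma-3+m+b<3g-3+l$. Let $\cG$ be the complement of the preimages of all these null sets under the forgetful maps.

For $X\in\cG$ we then have $3g-3+l\le3\gamma-3+m+b$. Substituting the bound for $b$ gives
\[
 2g+l\le4-2\gamma-(\delta-2)(4\gamma-4+m).
\]
Here $4\gamma-4+m\ge1$, because $\dim Q(Z\setminus S)\ge2$. Thus $\gamma=0$, $\delta=2$, $m\ge5$, and $(g,l)$ is $(2,0)$ or $(1,2)$. In the first case $S$ consists of five or six of the hyperelliptic branch values. In the second case $S$ consists of the four branch values and the common image of the two points of $I$. Both cases are described by standard maps.
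\end{proof}

Now let $E$ be a finite-dimensional real normed space and let $L:E\to Q(X)$ be a real-linear isometric embedding. In a local coordinate write
\[
 Lv=e(z)(v)\,dz^2,\qquad e(z)\in E^*_\CC:=\operatorname{Hom}_\RR(E,\CC).
\]
The curve $e$ is holomorphic. Let $\cE$ be the complex span of its values. Then $\dim\cE$ is the dimension of the complex span of $L(E)$, and injectivity of $L$ gives
\begin{equation}\label{eq:span}
 \cE+\overline\cE=E^*_\CC.
\end{equation}
We shall use two elementary facts. A holomorphic curve with $e\wedge e'\wedge\dots\wedge e^{(j)}\equiv0$ spans at most $j$ dimensions. A function holomorphic in $(z,\overline w)$ which vanishes for $w=z$ vanishes identically; we refer to this as polarization.

For $\lambda\in\CC\setminus\{0\}$ put
\[
 \Psi(z,\lambda)=\Re(\lambda e(z))\in E^*,\qquad
 \mu=\Psi_*\bigl(|\lambda|^{-3}\,dA(\lambda)\,dA(z)\bigr),
\]
where $dA$ is area. If $\lambda$ is regarded as a fibre coordinate on the square of the tangent bundle of $X$, these definitions do not depend on $z$. Integration in $\lambda$ gives, for Borel sets $B\subset X$ and $v\in E$,
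\begin{equation}\label{eq:tail}
 \int_{\{z\in B,\ |\Psi(z,\lambda)(v)|>1\}}|\lambda|^{-3}\,dA(\lambda)\,dA(z)=4\int_B|Lv|.
\end{equation}
In polar coordinates on $E^*\setminus\{0\}$ we have $\mu=r^{-2}dr\otimes\mu_0$, with $\mu_0$ a finite even measure on the sphere. By \eqref{eq:tail}, $\int|\xi(v)|\,d\mu_0(\xi)=4\|v\|$. Alexandrov's uniqueness theorem says that a finite even measure on the sphere is determined by these integrals; see \cite[Section~3.5]{Schneider}. Consequently \emph{$\mu$ depends only on the norm of $E$}, and not on $X$ or $L$.

Let $[e]:\widehat X\to\PP(E^*_\CC)$ be the holomorphic map defined by $e$. For $v\in E$ put
\[
 \nu_{L,v}=[e]_*|Lv|+[\overline e]_*|Lv|.
\]

\begin{lemma}\label{lem:measure}
Let $L_i:E\to Q(X_i)$, $i=1,2$, be real-linear isometric embeddings. Assume that $\dim_\RR E\ge5$, or that $E$ is a complex space and both maps are complex-linear. Then $\nu_{L_1,v}=\nu_{L_2,v}$ for all $v\in E$.
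\end{lemma}

\begin{proof}
Let $e_i,\Psi_i$ correspond to $L_i$. It suffices to find one Borel map $\tau$ on $E^*$ such that
\begin{equation}\label{eq:tau}
 \tau(\Psi_i(z,\lambda))=\{[e_i(z)],[\overline{e_i}(z)]\}\quad\text{almost everywhere},\qquad i=1,2.
\end{equation}
Indeed, let $K\subset\PP(E^*_\CC)$ be a Borel set invariant under conjugation. By \eqref{eq:tail} and \eqref{eq:tau},
\[
 \mu\{\xi:\tau(\xi)\subset K,\ |\xi(v)|>1\}=2\nu_{L_i,v}(K),\qquad i=1,2,
\]
and both measures are invariant under conjugation. In the complex-linear case $\tau$ exists because a complex-linear functional is determined by its real part. So assume $\dim_\RR E\ge5$. Then $\dim\cE\ge3$ for each embedding, by \eqref{eq:span}.

We first show that, for $e=e_1$ or $e_2$,
\begin{equation}\label{eq:regular}
 e\wedge e'\wedge e''\wedge\overline e\wedge\overline{e'}\ne0\quad\text{almost everywhere}.
\end{equation}
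Otherwise the product vanishes identically. By polarization we may evaluate its last two factors at an independent point $w$. Let $M_w$ be the span of $\overline e(w)$ and $\overline{e'}(w)$. For generic $w$ it has dimension two, and $e$ spans at most two dimensions modulo $M_w$. Hence $\dim(\cE+M_w)\le4$, so $M_w$ has dimension at most $4-\dim\cE\le1$ modulo $\cE$. The same bound then holds for $\overline\cE$ modulo $\cE$. This gives $\dim(\cE+\overline\cE)\le4$, contrary to \eqref{eq:span}.

On the open set where \eqref{eq:regular} holds, put
\[
 \Pi_z=\operatorname{span}_\RR(\Re e,\Im e),\qquad
 T_z=\operatorname{span}_\RR(\Re e,\Im e,\Re e',\Im e').
\]
There $\Psi$ is an immersion with tangent space $T_z$, independent of $\lambda$, as in Terracini's lemma. Moreover, $z\mapsto T_z$ is an immersion into the Grassmannian. Indeed, if its derivative vanished in a direction $\zeta\ne0$, then $\zeta e''$ would belong to $T_z\otimes\CC$.

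Cover these parts of the domains of $\Psi_1$ and $\Psi_2$ by countably many open sets on which the maps are real-analytic embeddings. Take two such sets $O,\widetilde O$, with data $e,\Psi$ and $\widetilde e,\widetilde\Psi$; they may come from the same $L_i$. Near each of its points, the set $C=O\cap\Psi^{-1}(\widetilde\Psi(\widetilde O))$ is defined by real-analytic equations. So $C\setminus\operatorname{int}C$ is a null set.

On $\operatorname{int}C$ the map $(w,\widetilde\lambda)=\widetilde\Psi^{-1}\Psi(z,\lambda)$ is a local diffeomorphism, and $\widetilde T_w=T_z$. Hence, locally, $w$ is independent of $\lambda$, and $z\mapsto w$ is a local diffeomorphism. An open piece of $\Pi_z$ lies in $\widetilde\Pi_w$, so these planes coincide, and
\[
 \widetilde e(w)=a\,e(z)+b\,\overline e(z)
\]
with smooth coefficients $a,b$. Apply $\partial_{\overline w}=\alpha\,\partial_z+\beta\,\partial_{\overline z}$, where $(\alpha,\beta)\ne(0,0)$. We obtain
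\[
 a\alpha\,e'+b\beta\,\overline{e'}\in\operatorname{span}(e,\overline e).
\]
By \eqref{eq:regular}, $a\alpha=b\beta=0$, so $a=0$ or $b=0$. Thus $[\widetilde e(w)]$ is $[e(z)]$ or $[\overline e(z)]$. After all the null sets $C\setminus\operatorname{int}C$ are removed, \eqref{eq:tau} defines a Borel map $\tau$ consistently on the image of what remains. Elsewhere we take $\tau$ constant.
\end{proof}

\section{Proof of Theorem~\ref{thm:finsler}}

The proof has three steps. In the first one, $E$ is a normed space of real dimension at least five, or a complex normed space of complex dimension two. An \emph{embedding} is an isometric map which is real-linear in the first case and complex-linear in the second.

\medskip

\noindent
\textbf{Step 1.}
\emph{There is a finite list of pairs $(Z,S)$, depending only on $E$, with the following property. For every embedding $L:E\to Q(X)$ there are a pair in the list and a nonconstant holomorphic map $p:\widehat X\to Z$ such that $L(E)\subset p^*Q(Z\setminus S)$ and all unramified points over $S$ are punctures of $X$.}

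\medskip

We may fix an embedding $L_0:E\to Q(X_0)$ and a vector $v_0\ne0$. By Lemma~\ref{lem:measure}, the measures $\nu_v=\nu_{L,v}$ do not depend on $L$. The support of $\nu_{v_0}$ is an algebraic curve with at most two components. On the normalization of each component fix a nonconstant meromorphic function $t$.

Given $L$, the image of $[e]$ is one of these components. Let $\Gamma$ be its normalization and $h:\widehat X\to\Gamma$ the lift of $[e]$. Write
\[
 Lv=q_v\,h^*(dt^2),\qquad q_v\in\CC(\widehat X).
\]
The ratios $q_v/q_{v_0}$ belong to the subfield $\CC(\Gamma)$. So the field $\mathbb K=\CC(\Gamma)(q_{v_0})$ contains every $q_v$. Let $Z$ be the compact Riemann surface with function field $\mathbb K$, and let $p:\widehat X\to Z$ be the induced map. Then $Lv=p^*\varphi_v$, where $\varphi_v$ is meromorphic on $Z$. It is integrable because $Lv$ is. Let $S$ be the set of all poles of the $\varphi_v$. An unramified point over $S$ is a pole of some $Lv$, and hence a puncture. It remains to show that only finitely many pairs $(Z,S)$ arise.

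Take a small disc $\Delta\subset\Gamma$ in general position, with coordinate $t$. Consider the sheets over $\Delta$ of $\widehat X$, and also of the conjugate surface if $[\overline e]$ has the same image as $[e]$. On them $Lv_0$, respectively its conjugate, has the form $a_i(t)\,dt^2$ with $a_i$ holomorphic and zero-free. Let $a_1$ come from a sheet of $\widehat X$. Define $b_j$ in the same way from $L_0$. Comparing the two expressions for the density of $\nu_{v_0}$ gives $\sum_i|a_i|=\sum_j|b_j|$.

Choose holomorphic square roots $\alpha_i$ of $a_i$ and $\beta_j$ of $b_j$. As in Calabi's rigidity argument \cite{Calabi}, polarization yields
\[
 \sum_i\alpha_i(t)\overline{\alpha_i(s)}=\sum_j\beta_j(t)\overline{\beta_j(s)}.
\]
As $s$ varies, the left sides span the same space of functions of $t$ as the $\alpha_i$. Hence $\alpha_1$ is a linear combination of the $\beta_j$. The polynomial $\prod_j(x^2-b_j)$ has coefficients in $\CC(\Gamma)$ and does not depend on $L$ or $\Delta$. We have shown that $\mathbb K\cong\CC(\Gamma)(a_1)$ embeds over $\CC(\Gamma)$ in its splitting field. There are therefore only finitely many possibilities for the covering $Z\to\Gamma$.

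Finally, the description by $L_0$ gives a finite set $\Lambda\subset\Gamma$ outside which the densities of all $\nu_v$ are locally bounded. Suppose that $\varphi_v$ has a pole at a point where $Z\to\Gamma$ has local degree $j$. In a coordinate $\zeta$ centered at its image, the density of $\nu_v$ is at least $c|\zeta|^{1/j-2}$ with $c>0$, which is unbounded. So $S$ lies over $\Lambda$, and the list is finite.

\medskip

\noindent
\textbf{Step 2.}
\emph{Assume \textup{(b)}. Then there is a standard map $\pi$ with $V_X=W_X^\pi$ for all $X\in U$.}

\medskip

Put $k=\dim_\RR N$ and $\ell=\dim_\RR\cT$. Let $\mathcal A$ be the set of $X\in U\cap\cG$ for which $V_X$ is none of the spaces $W^\pi_X$. It is a Borel set, by Lemma~\ref{lem:bundle}.

Fix $y\in N$ and put $E=T_y^*N$. For $X\in\mathcal A\cap F^{-1}(y)$, the space $V_X$ is the image of an embedding of $E$. In the holomorphic case this embedding is $dF_X^*$, which is complex-linear. Step~1 and Lemma~\ref{lem:generic} give a standard map $\pi$ such that $V_X\subset W^\pi_X$ and $\pi(X)$ is conformally equivalent to a surface in the finite list for $E$. The inclusion is strict, so the target of $\pi$ has real dimension greater than $k$.

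Only countably many points of a Teichm\"uller space are conformally equivalent to a given surface. Hence $\mathcal A\cap F^{-1}(y)$ lies in countably many fibres of standard maps, each of real dimension less than $\ell-k$. Therefore
\[
 \mathcal H^{\ell-k}(\mathcal A\cap F^{-1}(y))=0,\qquad y\in N.
\]
The map $F$ is locally Lipschitz. By Rademacher's theorem and Lemma~\ref{lem:blowup}, its differential exists and is surjective almost everywhere. The coarea formula \cite[3.2.11]{Federer}, applied in charts, now shows that $\mathcal A$ is a null set.

The finitely many closed sets $\{X\in U:V_X=W^\pi_X\}$ thus have dense union, and so they cover $U$. Any two of them are equal or disjoint. Since $U$ is connected, one of them is $U$.

\medskip

\noindent
\textbf{Step 3.}
\emph{The conditions \textup{(a)}, \textup{(b)} and \textup{(c)} are equivalent.}

\medskip

Lemma~\ref{lem:blowup}(i) shows that (a) implies (b). Assume (b), and take $\pi$ from Step~2. Near a given point choose product coordinates in which $\pi$ is a projection. Almost everywhere $\ker dF=\ker d\pi$. Since $F$ is Lipschitz, Fubini's theorem gives $F=G\circ\pi$ in these coordinates. Both $F$ and $\pi$ are local submetries, hence so is $G$. Its source and target have the same dimension.

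We claim that $G$ is locally injective. Otherwise there are points $Y_j\ne Y_j'$, tending to a common limit in its domain, with $G(Y_j)=G(Y_j')$. Apply Lemma~\ref{lem:blowup}(ii) to $G$ at the points $Y_j$, with $r_j=d_{\cT'}(Y_j,Y_j')$. The limit is a linear surjection between spaces of equal dimension which annihilates a unit vector. This is impossible.

For nearby $Y,Y'$, the submetry property gives a preimage of $G(Y')$ at distance $d_N(G(Y),G(Y'))$ from $Y$. By injectivity it is $Y'$. So the open map $G$ is locally distance-preserving, which is (c).

Finally, assume (c). By \cite[Theorem~A and Corollary~C]{MatveevTroyanov}, a distance-preserving bijection between manifolds with H\"older continuous Finsler metrics is a $C^1$ diffeomorphism preserving the norms. Hence $G\circ\pi$ is an isometric submersion. The proof of Theorem~\ref{thm:finsler} is complete.

\section{Proof of Theorem~\ref{thm:teich}}

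Condition (c) implies (a), and (a) implies (b) by Lemma~\ref{lem:blowup}. We prove in three steps that (b) implies (c). Composing $F$ with a hyperelliptic isomorphism if necessary, we may assume $2\gamma+m\ge5$.

\medskip

\noindent
\textbf{Step 1.}
\emph{Let $Y\in\cT_{\gamma,m}$. Every real-linear isometric embedding $L:Q(Y)\to Q(X)$ is complex-linear or conjugate-linear.}

\medskip

Put $E=Q(Y)$ and let $H\subset E^*_\CC$ be the space of complex-linear functionals. If $\dim_\CC E\ge3$, apply Lemma~\ref{lem:measure} to $L$ and the identity of $E$. It shows that the connected curve $[e](\widehat X)$ lies in the disjoint union $\PP(H)\cup\PP(\overline H)$, which is the assertion.

There remains the case $Y=\widehat\CC\setminus\{y_1,\dots,y_5\}$, where we take all $y_j$ finite. Then
\[
 E=\Bigl\{\frac{v_0+v_1y}{\prod_j(y-y_j)}\,dy^2:v_0,v_1\in\CC\Bigr\}.
\]
Identify $E^*$ with $H=\CC^2$ by taking real parts. For the identity embedding, $\Psi(y,\lambda)=\lambda(1,y)/\prod_j(y-y_j)$. A change of variables gives
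\begin{equation}\label{eq:density}
 d\mu(\xi)=\frac{dA(\xi_0)\,dA(\xi_1)}{|P(\xi)|},\qquad
 P(\xi)=\prod_{j=1}^5(\xi_1-y_j\xi_0).
\end{equation}

For the embedding $L$ write $e(z)(v)=A(z)v+\overline{B(z)v}$, where $A,B$ take values in $H$, $A$ is holomorphic and $B$ is anti-holomorphic. Then $\Psi(z,\lambda)=\lambda A(z)+\overline\lambda B(z)$. Its Jacobian has modulus a constant multiple of $|\lambda|^2|D(z)|$, where
\[
 D=\det(e,e',\overline e,\overline{e'})
\]
is computed in a real basis and is real-valued. Since $\mu$ is absolutely continuous, Sard's theorem gives $D\not\equiv0$. Where $D\ne0$, each local branch of $\Psi$ contributes to $\mu$ a density which is a constant multiple of $|\lambda|^{-5}|D|^{-1}$. This contribution cannot exceed \eqref{eq:density}. By continuity,
\[
 |P(\lambda A+\overline\lambda B)|\le C|D|,\qquad|\lambda|=1,
\]
everywhere on $X$, with a constant $C$. The coefficients of $\lambda^5$ and $\lambda^{-5}$ give
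\begin{equation}\label{e:lower}
 |P(A)|\le C|D|,\qquad|P(B)|\le C|D|.
\end{equation}

We claim that $\dim\cE=2$. By \eqref{eq:span}, $\dim\cE\ge2$. If $P(A)$ and $P(B)$ both vanish identically, then each of $A,B$ takes values in a line, and the claim follows. Otherwise one of $P(A)$, $\overline{P(B)}$ is a nonzero meromorphic differential $\omega$ of order ten on $\widehat X$. Since $|D|$ transforms like $|\omega|$, the function
\[
 f=\log|D|-\log|\omega|
\]
is well defined. By \eqref{e:lower}, it is smooth and bounded below on the complement of a finite subset of $\widehat X$. On that set write
\[
 e''=c_1e+c_2e'+c_3\overline e+c_4\overline{e'}.
\]
Differentiating the determinant, we find
\[
 D_z=c_2D,\qquad D_{\overline z}=\overline{c_2}D,\qquad
 D_{z\overline z}=(|c_2|^2-|c_4|^2)D.
\]
Thus $f_{z\overline z}=-|c_4|^2$. A superharmonic function which is bounded below extends across isolated points. So $f$ is constant, $c_4\equiv0$, and polarization gives
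\[
 e(z)\wedge e'(z)\wedge e''(z)\wedge\overline e(w)=0
\]
for all $z,w$ in a disc. If $\dim\cE\ge3$, then for generic $z$ the first three factors span a three-dimensional subspace of $\cE$ containing $\overline\cE$. Then $\cE=\overline\cE$ has dimension three, contrary to \eqref{eq:span}. The claim is proved.

Hence $L(E)$ is a complex subspace, and $J=L^{-1}iL$ generates a circle of isometries of $E$. Their adjoints preserve $\mu$, and so they preserve the set $\{P=0\}$ where its density is unbounded. By connectedness they preserve each of its five lines. The annihilators of these lines are five distinct complex lines in $E$, each invariant under $J$. On each of them the norm is Euclidean, so $J=\pm i$ there. Two of the lines carry the same sign, and they span $E$. Therefore $J=\pm i$ on $E$.

\medskip

\noindent
\textbf{Step 2.}
\emph{For every $X\in U$ there are a standard map $\pi:\cT\to\cT_{\gamma,m}$ and an extended mapping class $\sigma$ such that $F(X)=\sigma(\pi(X))$.}

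\medskip

Let first $X\in U\cap\cG$. By Lemma~\ref{lem:bundle} and Step~1, there is a complex-linear isometric embedding $L:Q(Y)\to Q(X)$, where $Y$ is $F(X)$ or its conjugate surface. We use \cite[Theorem~1.3]{GG}: if $2\gamma+m\ge5$, every such embedding is a constant multiple of $p^*$ for a holomorphic map $p:\widehat X\to\widehat Y$. Each puncture of $Y$ is a pole of some element of $Q(Y)$, so its unramified preimages are punctures of $X$. Lemma~\ref{lem:generic} gives a standard map $\pi$ with $\pi(X)$ conformally equivalent to $Y$. Thus $F(X)=\sigma(\pi(X))$ for some $\sigma$, which is allowed to permute the punctures.

The extended mapping class group acts properly discontinuously. Hence the closed sets $\{F=\sigma\circ\pi\}$ form a locally finite family in $U$. Their union contains the dense set $U\cap\cG$, so it is all of $U$.

\medskip

\noindent
\textbf{Step 3.}
\emph{One map $\sigma\circ\pi$ agrees with $F$ on all of $U$.}

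\medskip

Let $F_1\ne F_2$ be two maps of the form $\sigma\circ\pi$. We check that the real-analytic set $\{F_1=F_2\}$ has real codimension at least two. If both maps are holomorphic, or both are anti-holomorphic, it is a proper complex analytic set. In the mixed case, suppose that it contains a piece of a real hypersurface, with tangent space $M$ at some point. On $M\cap iM$ the two differentials agree, while one is complex-linear and the other is conjugate-linear. So they vanish on this complex hyperplane. This is impossible, because they are surjective and the target has complex dimension at least two.

Remove from $U$ the points which belong to the sets $\{F=F_i\}$ for two different maps $F_1,F_2$. The removed set is closed and locally lies in finitely many real-analytic sets of codimension at least two. Its complement is therefore connected and dense. On this complement the closed sets from Step~2 are pairwise disjoint and locally finite, so one of them contains it. By continuity, $F=\sigma\circ\pi$ on $U$. This is (c), and Theorem~\ref{thm:teich} follows.

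\end{document}
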